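# Large N limit of Gaussian matrices on the zero fibre of the moment map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $2g$ independent GUE matrices conditioned on the relation $[X_1,Y_1]+\dots+[X_g,Y_g]=0$ converge strongly as $N\to\infty$, for every $g\ge2$. The same holds for any quadratic Lie relation of rank at least four, and for the non-convex matrix models that penalise such a relation, at every coupling. The limit is described by a planar formula and an operator model, and it commutes with the limit of infinite coupling. The proof first writes the measure as two Gaussian layers above a Lagrange multiplier. It then shows, by moving planes and a maximum principle, that the non-convex energy of the multiplier has a unique minimiser. A spectral gap finally allows us to replace both layers by polynomials.

## 1. Introduction

The equation
$$[X_1,Y_1]+\dots+[X_g,Y_g]=0\tag{1}$$
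in Hermitian $N\times N$ matrices defines the zero fibre of the moment map for simultaneous unitary conjugation. In geometry, this cone models the space of unitary representations of a genus $g$ surface group near the trivial representation [GM]. In algebra, (1) is the relation of the preprojective algebra of the $g$-loop quiver [EG]. In physics, it is the Gauss law of gauged matrix mechanics. The Gaussian measure conditioned on (1) is then the classical Gibbs state of $g$ gauged matrix oscillators, whose quantum version is studied in [AMMPV].

We ask whether this measure has a large $N$ limit. The question belongs to two lines of work. McCarthy [McC] proposed to study random matrices subject to algebraic relations, and treated commuting Hermitian tuples. For the group analogue of (1), Magee [Mag] found the limit of expected normalised traces.

On the other hand, conditioning is the limit of infinite coupling of a matrix model. Large $N$ limits of multi-matrix models are known for small or convex interactions [GMS06, GS], and strong convergence has been obtained by transport from the GUE [JNP]. Guionnet and Maurel-Segala [GMS22] began the study of the opposite, low temperature regime, and point out that it is open for most models. Their main example contains the case $g=1$ of our problem, which is Hoppe's model [Hop, KKN]. There the eigenvalue energy is convex, and both matrices collapse to zero at infinite coupling. For $g\ge 2$, neither the matrix potential nor the eigenvalue energy is convex.

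Our main result settles the case $g\ge2$. Traces and operator norms of all polynomials converge almost surely, at every coupling, including the infinite one. The limit at infinite coupling satisfies (1) and generates a non-commutative factor.

The first part of the proof introduces a Lagrange multiplier, as in [Hop, KKN]. Its eigenvalues form a log-gas held together by their mutual attraction. The general theory of such gases [BGK] assumes uniqueness of the equilibrium measure, and we have to prove it. The second part recovers the matrices from the multiplier. They are images of GUE matrices under random linear operators, and we show that these operators can be approximated by polynomials with a small error in operator norm.

## 2. Definitions and main results

### 2.1. Gaussian measure and moment map

Let $N\ge2$. Denote by $\mathcal H_N$ the space of Hermitian $N\times N$ matrices and by $\mathcal H_N^0$ its traceless subspace. We use the inner product $\langle A,B\rangle=N\,\mathrm{Tr}(AB)$, with norm $|\cdot|$, and extend it to tuples by summation. The standard Gaussian measure $\gamma$ on $\mathcal H_N^g$ is the law of $g$ independent GUE matrices. We write $\|\cdot\|$ for operator norms, $\mathrm{tr}=\frac1N\mathrm{Tr}$ and $\mathrm{ad}_A=[A,\cdot\,]$.

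Throughout, we fix $g\ge2$ and $1=\theta_1\ge\theta_2\ge\dots\ge\theta_g>0$, and set
$$\mu(X,Y)=i\sum_{a=1}^g\theta_a[X_a,Y_a]\in\mathcal H_N^0 .$$
For $0<\beta<\infty$, consider the probability measure
$$\mathbb P_{N,\beta}(dX,dY)=\frac1{Z_{N,\beta}}\,e^{-\frac\beta2|\mu(X,Y)|^2}\,\gamma(dX)\gamma(dY).$$
By Proposition 3.1 below, it has a weak limit $\mathbb P_{N,\infty}$ as $\beta\to\infty$, supported on $\{\mu=0\}$. We call this limit the *Gaussian measure conditioned on $\mu=0$*.

### 2.2. Strong convergence

A sequence of matrix tuples $W_N$ *converges strongly* to a tuple $w$, in a $C^*$-algebra with faithful tracial state $\tau$, if for every non-commutative $*$-polynomial $P$,
$$\mathrm{tr}\,P(W_N)\to\tau(P(w))\qquad\text{and}\qquad\|P(W_N)\|\to\|P(w)\|.$$
We use the following extension of the theorem of Haagerup and Thorbjørnsen [HT].

**Theorem 2.1** ([Mal, Theorem 1.6]). *Assume that $W_N$ almost surely converges strongly to $w$. Let $G_N$ be a tuple of independent GUE matrices, independent of $W_N$. Then $(W_N,G_N)$ almost surely converges strongly to $(w,s)$, where $s$ is a free semicircular system free from $w$.*

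### 2.3. Equilibrium measure

For $\beta\in(0,\infty]$, put $\kappa=1/(4\beta)$ and
$$K(x)=-\log|x|+\frac12\sum_{a=1}^g\log(1+\theta_a^2x^2)+\kappa x^2,\qquad I(\nu)=\iint K(x-y)\,\nu(dx)\nu(dy).$$
Since $\theta_1=1$,
$$K(x)\ge A(x)+\kappa x^2\ge0,\qquad\text{where } A(x)=\tfrac12\log(1+\theta_2^2x^2).\tag{2}$$
Let $I_*$ be the infimum of $I$ over probability measures on $\mathbb R$.

**Proposition 2.2.** *The functional $I$ has a minimiser, unique up to translation. The minimiser $\rho$ of mean zero is even and has a bounded density. Its support is an interval $[-R,R]$. The function $U=K*\rho$ is continuous, equals $I_*$ on $[-R,R]$, and is strictly larger elsewhere.*

**Remark.** Away from $0$, the Fourier transform of $K$ is $\pi|\xi|^{-1}\big(1-\sum_ae^{-|\xi|/\theta_a}\big)$. It is positive when $g=1$, but negative at low frequencies when $g\ge2$. Hence $I$ is not convex.

### 2.4. Large N limit and master field

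**Theorem 2.3.** *Let $\beta\in(0,\infty]$. There is a self-adjoint tuple $(x,y)=(x_1,\dots,x_g,y_1,\dots,y_g)$ in a $C^*$-algebra with faithful tracial state $\tau$ with the following property. For every sequence $\beta_N\in(0,\infty]$ tending to $\beta$, independent samples $(X^N,Y^N)$ of $\mathbb P_{N,\beta_N}$ almost surely converge strongly to $(x,y)$.*

We call $(x,y)$ the *master field* at coupling $\beta$. The proof constructs it from a variable of law $\rho$ and a free semicircular system, see (13) and (14).

Its moments are explicit in terms of $\rho$. Put $z_a=(x_a+iy_a)/\sqrt2$, and let $w=u_1\cdots u_n$ be a word in the letters $z_a,z_a^*$. Place the letters in order on the boundary of a disc. Let $NC(w)$ be the set of non-crossing pairings that match each $z_a$ with a $z_a^*$. The chords of such a pairing cut the disc into faces. Denote by $\ell(j)$ and $r(j)$ the faces met just before and just after the $j$-th letter.

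**Theorem 2.4.** *The master field has the following properties.*

1. *For every word $w$,*
$$\tau(w)=\sum_{\pi\in NC(w)}\int\ \prod_{a}\ \prod_{j:\,u_j=z_a}\frac1{1+i\theta_a(t_{\ell(j)}-t_{r(j)})}\ \prod_{f\text{ face of }\pi}\rho(dt_f).$$
2. *The trace and the norm of any polynomial in $(x,y)$ are continuous in $\beta\in(0,\infty]$. For $\beta=\infty$, we have $\sum_a\theta_a[x_a,y_a]=0$.*
3. *There is $c>0$ such that every $b$ in the von Neumann algebra generated by $(x,y)$ satisfies*
$$\|[x_1,b]\|_2^2+\|[x_2,b]\|_2^2\ge c\,\|b-\tau(b)\|_2^2,$$
*where $\|b\|_2^2=\tau(b^*b)$. In particular this algebra is a non-commutative factor.*
4. *For $\beta<\infty$, $\ N^{-2}\log Z_{N,\beta}\to\frac34-\frac12\log\beta-I_*$.*

**Example.** For $\beta=\infty$, point 1 and the identity (5) below, with $\varphi(x)=x$, give $\sum_a\tau(z_a^*z_a)=g-1$. Without conditioning the sum equals $g$.

**Remark.** Let $W_1,\dots,W_d$ be independent GUE matrices and $\Theta$ a real antisymmetric matrix of rank $2g\ge4$. An orthogonal change of variables turns $i\sum\Theta_{jk}[W_j,W_k]$ into a multiple of $\mu$, and leaves $d-2g$ independent GUE matrices. Theorems 2.1 and 2.3 therefore cover every such relation.

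**Remark.** Our conditioning corresponds to the weight $\delta(\mu)$. We do not treat the Hausdorff measure on $\{\mu=0\}$ used in [McC], which differs from it by a Jacobian.

### Outline of the paper

Section 3 introduces the multiplier. Section 4 proves Proposition 2.2. Section 5 deduces that the multiplier converges strongly. Section 6 proves the spectral gap and concludes the proofs of Theorems 2.3 and 2.4. The appendix computes a Fourier multiplier used in Section 4.

## 3. Decomposition of the measure into Gaussian layers

For $X\in\mathcal H_N^g$, define $\partial_X:\mathcal H_N^0\to\mathcal H_N^g$ by $\partial_XM=(i\theta_a[M,X_a])_a$. Its adjoint is $\partial_X^*Y=\mu(X,Y)$. The non-negative operators
$$\Delta_X=\partial_X^*\partial_X=\sum_a\theta_a^2\,\mathrm{ad}_{X_a}^2\quad\text{on }\mathcal H_N^0,\qquad D_X=\partial_X\partial_X^*=\big(\theta_a\theta_b\,\mathrm{ad}_{X_a}\mathrm{ad}_{X_b}\big)_{a,b}\quad\text{on }\mathcal H_N^g$$
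have the same non-zero spectrum. Set $\Phi_\beta(t)=(1+\beta t)^{-1/2}$ and $\Phi_\infty=1_{\{0\}}$. For a finite configuration $m$ of real numbers, put
$$E(m)=\sum_{p\ne q}K(m_p-m_q).$$

**Proposition 3.1.** *For every $\beta\in(0,\infty]$, the function $e^{-E}$ is integrable on $\{m\in\mathbb R^N:\sum m_p=0\}$. Let $M\in\mathcal H^0_N$ be unitarily invariant, with eigenvalue density proportional to $e^{-E}$. Let $G,G'$ have law $\gamma$, with $M,G,G'$ independent, and set*
$$X_a=(1+\theta_a^2\,\mathrm{ad}_M^2)^{-1/2}G_a,\qquad Y=\Phi_\beta(D_X)\,G'.\tag{3}$$
*For $\beta<\infty$, the pair $(X,Y)$ has law $\mathbb P_{N,\beta}$. For $\beta=\infty$, its law is the weak limit of these measures, and $\mu(X,Y)=0$.*

*Proof.* By (2), $e^{-E(m)}\le\prod_{p<N}\big(1+\theta_2^2(m_p-m_N)^2\big)^{-1}$, which is integrable.

Let $\beta<\infty$. Since $|\mu|^2=\langle Y,D_XY\rangle$, the law of $Y$ given $X$ under $\mathbb P_{N,\beta}$ is Gaussian with covariance $(1+\beta D_X)^{-1}$. The density of $X$ with respect to $\gamma$ is proportional to $\det(1+\beta\Delta_X)^{-1/2}$, hence to
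$$\int_{\mathcal H_N^0}\exp\Big(-\frac12|\partial_XM|^2-\frac{|M|^2}{2\beta}\Big)\,dM .$$
We regard the integrand as a joint density of $(M,X)$. We have $|\partial_XM|^2=\sum_a\theta_a^2\langle X_a,\mathrm{ad}_M^2X_a\rangle$. Given $M$, the matrices $X_a$ are therefore independent and Gaussian, with covariance $(1+\theta_a^2\mathrm{ad}_M^2)^{-1}$.

Each pair $p<q$ of eigenvalues of $M$ contributes the eigenvalue $(m_p-m_q)^2$ to $\mathrm{ad}_M^2$, with multiplicity two. So the density of $M$ is proportional to
$$e^{-|M|^2/(2\beta)}\prod_{p<q}\prod_a\big(1+\theta_a^2(m_p-m_q)^2\big)^{-1}.$$
As $M$ is traceless, $|M|^2=\sum_{p<q}(m_p-m_q)^2$. Weyl's integration formula now gives the eigenvalue density $e^{-E}$.

As $\beta\to\infty$, the law of $M$ converges in total variation, by monotone convergence, and $\Phi_\beta\to\Phi_\infty$ pointwise. This gives the weak limit. Finally, $\Phi_\infty(D_X)$ is the projection onto $\ker\partial_X^*$. ∎

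## 4. Uniqueness of the equilibrium measure

This section proves Proposition 2.2. We write $\omega_a=1/\theta_a$, so that $\omega_1=1$ and $\omega_a\ge1$.

### 4.1. Existence and regularity

If $I(\nu)\le C$, then by (2) some translate of $\nu$ satisfies $\int A\,d\nu\le C$. A minimising sequence is thus tight after translation. Since $I$ is lower semicontinuous, a minimiser $\rho$ exists. Let $S$ be its support and $U=K*\rho$.

If $I(\nu)<\infty$, expanding $I((1-t)\rho+t\nu)$ at $t=0$ gives $\int U\,d\nu\ge I_*$. Apply this to normalised restrictions of Lebesgue measure and of $\rho$. We get $U\ge I_*$ almost everywhere for both measures. Since $\int U\,d\rho=I_*$ and $U$ is lower semicontinuous, $U\le I_*$ on $S$. By (2), $U$ tends to infinity at infinity, so $S$ is compact. We translate $\rho$ to have mean zero, and set $R=\max S$.

Define
$$h(z)=\int\log|z-y|\,\rho(dy),\qquad\mathcal G(z)=\int\frac{\rho(dy)}{z-y},\qquad k(x)=\sum_ah(x+i\omega_a).$$
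On the real line,
$$U=V-h,\qquad V(x)=k(x)+\kappa x^2+\text{constant},\tag{4}$$
and $V'$ extends holomorphically to the strip $|\mathrm{Im}\,z|<1$. Push $\rho$ forward by $x\mapsto x+\varepsilon\varphi(x)$, with $\varphi$ smooth, and differentiate $I$ at $\varepsilon=0$. This gives
$$\iint\frac{\varphi(x)-\varphi(y)}{x-y}\,\rho(dx)\rho(dy)=2\int V'\varphi\,d\rho.\tag{5}$$
The choice $\varphi(x)=1/(z-x)$ yields the classical quadratic equation (see [DKM])
$$(\mathcal G(z)-V'(z))^2=V'(z)^2-2\int\frac{V'(z)-V'(x)}{z-x}\,\rho(dx).$$
Its right-hand side is holomorphic in the strip. Hence $\mathcal G$ is bounded, and extends continuously to $\mathbb R$ from each side. It follows that $\rho$ has a bounded density, and that $h$ and $F=\mathrm{Re}\,\mathcal G=\partial_xh$ are continuous on $\mathbb C$.

Write $f=F|_{\mathbb R}$. The function $v=U-I_*$ is $C^1$ and non-negative. Both $v$ and $v'$ vanish on $S$, and
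$$v'(x)=k'(x)+2\kappa x-f(x).\tag{6}$$

### 4.2. Symmetry

We use the method of moving planes [GNN]. See [CCV] for its use with other logarithmic interactions.

**Lemma 4.1.** *The measure $\rho$ is even, and $f\ge0$ on $[0,\infty)$.*

*Proof.* For $\lambda\ge0$, set $h_\lambda(z)=h(z)-h(2\lambda-\bar z)$ on the half-plane $H_\lambda=\{\mathrm{Re}\,z>\lambda\}$. This function is continuous up to the boundary, and vanishes on the boundary and at infinity. It is superharmonic on $H_\lambda\setminus S$. Consider the property
$$(P_\lambda)\qquad k(x)\ge k(2\lambda-x)\quad\text{for all }x\in[\lambda,R].$$
It holds vacuously for $\lambda>R$.

Assume $(P_\lambda)$. For $x\in S\cap H_\lambda$ we have $v(x)=0\le v(2\lambda-x)$. By (4),
$$h_\lambda(x)\ge k(x)-k(2\lambda-x)+4\kappa\lambda(x-\lambda)\ge0 .$$
The minimum principle gives $h_\lambda\ge0$ on $H_\lambda$.

Assume moreover that $\lambda>0$. Since $\rho$ has mean zero, $h_\lambda(z)=2\lambda\,\mathrm{Re}(1/z)+O(|z|^{-2})$ at infinity. So $h_\lambda$ is a non-zero, non-negative harmonic function on the quadrant $H_\lambda\cap\{\mathrm{Im}\,z>0\}$. It is therefore positive there, and Hopf's lemma gives $\partial_xh_\lambda(\lambda+i\omega_a)>0$. Thus the quotient
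$$\frac{k(x)-k(2\lambda-x)}{x-\lambda},$$
extended by $2k'(\lambda)$ at $x=\lambda$, is positive for all $x\ge\lambda$. It is jointly continuous in $(x,\lambda)$, so $(P_{\lambda'})$ holds for $\lambda'$ near $\lambda$.

The set of $\lambda>0$ satisfying $(P_\lambda)$ is thus open, closed in $(0,\infty)$ and non-empty. Hence $h_\lambda\ge0$ on $H_\lambda$ for all $\lambda>0$. Differentiating at $z=\lambda$ gives $f(\lambda)\ge0$. Letting $\lambda\to0$ gives $h_0\ge0$ on $H_0$. The same argument for the mirror image of $\rho$ gives $h_0\le0$. So $h_0=0$, and $\rho$ is even. ∎

### 4.3. Connectedness of the support

For $r\ne0$, let
$$B(r)=\frac1{2\pi}\Big(\frac1{r^2}-\frac{\pi^2}{\sinh^2\pi r}\Big),\qquad J(r)=\frac1{2\pi}\Big(\frac1{r^2}+\frac{\pi^2}{\sinh^2\pi r}\Big),$$
and define
$$Tu(x)=u(x)+\int_0^\infty\big(2u(x)-u(x+r)-u(x-r)\big)J(r)\,dr.\tag{7}$$
By Lemma A.1, the kernels $B$ and $J$ are positive and strictly decreasing in $|r|$. Moreover, $T$ is the Fourier multiplier $|\xi|/(1-e^{-|\xi|})$, and convolution by $B$ is the multiplier $|\xi|/(e^{|\xi|}-1)$.

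**Lemma 4.2.** *We have $v'>0$ on $(0,\infty)\setminus S$. Consequently $S=[-R,R]$, and $v>0$ outside $S$.*

*Proof.* Let $P_s$ and $\Lambda$ be the multipliers $e^{-s|\xi|}$ and $|\xi|$. The function $f$ is in $L^2$, and $F$ is its bounded harmonic extension to the upper half-plane. So $k'=\sum_aP_{\omega_a}f$. As $\omega_1=1$, comparing multipliers gives, in the sense of distributions,
$$T(k'-f)=-\Lambda f+\sum_{a\ge2}B*P_{\omega_a-1}f .$$
Near a point of $\mathbb R\setminus S$, the function $F$ is harmonic and even in $\mathrm{Im}\,z$. Hence $\Lambda f=-\partial_yF$ vanishes there.

If $u$ is bounded, odd, non-zero and non-negative on $(0,\infty)$, then for $x>0$,
$$B*u(x)=\int_0^\infty\big(B(x-y)-B(x+y)\big)u(y)\,dy>0 .$$
The same holds with a Poisson kernel in place of $B$. Formula (7) leaves linear functions unchanged. So (6) and Lemma 4.1 give
$$Tv'(x)>0\qquad\text{for all }x\in(0,\infty)\setminus S.\tag{8}$$

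Suppose that $v'\le0$ at some point of $(0,\infty)\setminus S$. The function $v'$ is continuous and odd, vanishes on $S$, and has a non-negative lower limit at $+\infty$. Its minimum over $[0,\infty)$ is then attained at some $x_0\in(0,\infty)\setminus S$, with $v'(x_0)\le0$. Folding the negative half-line onto the positive one, we get
$$Tv'(x_0)=v'(x_0)\Big(1+2\int_0^\infty J(x_0+y)\,dy\Big)+\mathrm{p.v.}\!\int_0^\infty\big(v'(x_0)-v'(y)\big)\big(J(x_0-y)-J(x_0+y)\big)\,dy .$$
The folding is legitimate because $v'(y)=O(|y|)$ and $J(y)=O(y^{-2})$ at infinity. Both terms are non-positive, which contradicts (8).

So $v$ is non-decreasing on $[0,\infty)$, and strictly increasing off $S$. Since $v\ge0$ and $v(R)=0$, the remaining claims follow. ∎

### 4.4. Comparison of two minimisers

*End of the proof of Proposition 2.2.* Let $\rho_1,\rho_2$ be minimisers of mean zero, with $R_1\le R_2$. We index the objects above accordingly.

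Each $F_j$ is harmonic in the open first quadrant. It vanishes on the imaginary axis and at infinity, is non-negative on the positive real axis, and is not identically zero. It is therefore positive in the quadrant, and $\partial_xF_j(i\omega_a)>0$ by Hopf's lemma. So $k_2'/k_1'$ extends to a positive continuous function on $[0,R_2]$. Set
$$t=\min\Big(1,\ \min_{[0,R_2]}\frac{k_2'}{k_1'}\Big),\qquad W=F_2-tF_1 .$$
On $[0,R_2]$ we have $v_2'=0$ and $v_1'\ge0$. By (6),
$$W(x)=k_2'(x)-tk_1'(x)+2\kappa(1-t)x+tv_1'(x)\ge0 .$$
The function $W$ is harmonic on $H_0\setminus[0,R_2]$, and vanishes on the imaginary axis and at infinity. Hence $W\ge0$ on $H_0$.

Suppose that $W$ is not identically zero. Then it is positive in the first quadrant, and $\partial_xW(i\omega_a)>0$. Summing over the heights $\omega_a$ gives $k_2'/k_1'>t$ on $[0,R_2]$, which forces $t=1$. Both measures are even and have mass one, so $\mathcal G_2-\mathcal G_1\sim\alpha z^{-n}$ at infinity, with $\alpha$ real and non-zero, and $n\ge3$. Its real part $W$ then changes sign in $H_0$, a contradiction.

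Thus $F_2=tF_1$. The behaviour at infinity gives $t=1$, and $\rho_1=\rho_2$. ∎

## 5. Large N limit of the multiplier

Fix a sequence $\beta_N\to\beta$. Let $\kappa_N,K_N,E_N$ correspond to $\beta_N$, and let $K,U,\rho,R,I_*$ correspond to $\beta$. We view the eigenvalues as a point of $\mathbb R^N$ modulo translations. This space carries the Lebesgue measure of the slice $\{m_q=0\}$, which does not depend on $q$. Put $\mathcal Z_N=\int e^{-E_N}$.

**Proposition 5.1.** *The matrix $M$ of Proposition 3.1 almost surely converges strongly to a variable $\mathsf m$ of law $\rho$. Moreover $N^{-2}\log\mathcal Z_N\to-I_*$.*

We adapt the large deviation arguments of [BG, BDG] to a gas without external potential. The *median* of $n$ points means the $\lceil n/2\rceil$-th smallest one.

**Lemma 5.2.** *For $N$ in an infinite set, let $m^N$ be a configuration of $N$ or $N-1$ points, with median $0$ and empirical measure $\nu_N$. Assume that $\limsup N^{-2}E_N(m^N)\le I_*$. Then*
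$$N^{-2}E_N(m^N)\to I_*,\qquad\nu_N\to\rho\ \text{ weakly},\qquad\int K_N*\rho\ d\nu_N\to I_* .$$

*Proof.* By (2), $E_N(m)\ge\sum_q\mathcal S_q$, where $\mathcal S_q=\sum_pA(m_p-m_q)$. If we centre each configuration at a point minimising $\mathcal S_q$, the empirical measures are therefore tight. Let $\nu$ be the limit of a subsequence.

Let $\chi:\mathbb R\to[0,1]$ be continuous with compact support. For each $L$, the function $\chi\min(K_N,L)$ converges uniformly to $\chi\min(K,L)$, and the diagonal terms contribute $O(L/N)$. Letting $L\to\infty$, we get along the subsequence
$$\liminf N^{-2}\sum_{p\ne q}(\chi K_N)(m_p-m_q)\ge\iint(\chi K)(x-y)\,\nu(dx)\nu(dy).\tag{9}$$
Letting $\chi\uparrow1$ shows that $\nu$ is a minimiser, hence a translate of $\rho$. This gives the first claim. Since $\rho$ is even with connected support, its only median is $0$. This gives the second claim.

Now take $\chi=1$ on $[-2R,2R]$, with support in $[-2R-1,2R+1]$. The right-hand side of (9) is then $I_*$. So the pairs at distance more than $2R+1$ contribute $o(N^2)$ to the energy.

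For $|u|\ge1$, $K_N(u)$ is comparable to $\log(1+u^2)+\kappa_Nu^2$, uniformly in $N$. Hence $K_N(x-y)\le CK_N(x-y')$ whenever $|x|\ge3R+3$ and $|y|,|y'|\le R+1$. For large $N$, at least half of the points lie in $[-R-1,R+1]$. Averaging over those points $y'$ gives
$$\int_{|x|\ge3R+3}K_N*\rho\ d\nu_N\to0 .$$
On $[-3R-3,3R+3]$, the function $K_N*\rho$ converges uniformly to the continuous function $U$. The third claim follows. ∎

*Proof of Proposition 5.1.* **Energy.** In the integral defining $\mathcal Z_N$, the value of $m_N$ may be fixed arbitrarily. We average it under $\rho$. Since $\rho$ has a bounded density, Jensen's inequality gives
$$\mathcal Z_N\ge C^{-N}\int e^{-E_N}\,d\rho^{\otimes N}\ge e^{-N^2(I_*+o(1))}.$$
Also $E_N\ge N\min_q\mathcal S_q$. For $0<t<1$ and $N\ge2/t$, we deduce
$$\int e^{-tE_N}\le\sum_q\int e^{-tN\mathcal S_q}\le N(\pi/\theta_2)^{N-1}.$$
Write $e^{-E_N}=e^{-(1-t)E_N}e^{-tE_N}$, with $t$ small. For every $\varepsilon>0$ and large $N$, the two bounds give
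$$\mathbb P\big(E_N\ge N^2(I_*+\varepsilon)\big)\le e^{-\varepsilon N^2/2}.\tag{10}$$
Lemma 5.2 implies $\inf E_N\ge N^2(I_*-o(1))$. So the same splitting also gives $N^{-2}\log\mathcal Z_N\to-I_*$. By (10), the Borel–Cantelli lemma and Lemma 5.2, the empirical measure centred at its median converges almost surely to $\rho$.

**Outliers.** Fix $\delta>0$, and put $\eta=\inf_{|x|\ge R+\delta}U(x)-I_*$. This is positive by Proposition 2.2. Condition on $m'=(m_1,\dots,m_{N-1})$, represented with median $0$, and let $\nu'$ be its empirical measure. The conditional density of $m_N$ is proportional to $e^{-2(N-1)U_N}$, where $U_N=K_N*\nu'$. We claim that for some $\varepsilon>0$ and all large $N$,
$$E_N(m')\le N^2(I_*+\varepsilon)\quad\Longrightarrow\quad\mathbb P\big(|m_N|\ge R+\delta\ \big|\ m'\big)\le e^{-\eta N}.\tag{11}$$

If not, the conclusion fails along a sequence of configurations $m'$ to which Lemma 5.2 applies. Along it, $\int U_N\,d\rho\to I_*$, and Jensen's inequality gives
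$$\int e^{-2(N-1)U_N}dx\ge e^{-2N(I_*+o(1))}.$$
For large $N$ we have $U_N(x)\ge\frac12A\big((|x|-R-1)_+\big)$. So $\int e^{-4U_N}dx$ is bounded, and $U_N$ tends to infinity at infinity, uniformly in $N$. By lower semicontinuity, $\liminf U_N(x_N)\ge U(x)$ whenever $x_N\to x$. Thus $U_N\ge I_*+\eta-o(1)$ uniformly on $\{|x|\ge R+\delta\}$, and
$$\int_{|x|\ge R+\delta}e^{-2(N-1)U_N}dx\le e^{-2N(I_*+\eta-o(1))}.$$
The ratio of the two integrals is eventually smaller than $e^{-\eta N}$. This contradiction proves (11).

Deleting a point does not increase the energy, as $K_N\ge0$. We combine (10), (11), exchangeability and the Borel–Cantelli lemma. Almost surely, for large $N$, each eigenvalue lies within $R+\delta$ of the median of the others. These medians are order statistics of rank $N/2+O(1)$, so they differ uniformly by $o(1)$ from the median $\bar m$ of all eigenvalues. Hence $M-\bar m$ converges strongly to $\mathsf m$. Finally $\bar m\to0$, because $\mathrm{tr}\,M=0$ and $\rho$ has mean zero. ∎

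## 6. Convergence towards the master field

We realise the samples by (3), independently for different $N$. By Proposition 5.1, almost surely the spectrum of $M$ eventually has diameter at most $2R+1$.

### 6.1. Linear images of Gaussian matrices

The next bound turns approximation of linear maps on $\mathcal H_N^g$ into approximation of matrices in operator norm.

**Lemma 6.1.** *Let $L$ be a linear operator on $(\mathcal H_N^g,|\cdot|)$ of norm at most $\varepsilon$, and let $G$ have law $\gamma$. For $t\ge4$,*
$$\mathbb P\big(\max_a\|(LG)_a\|>2t\varepsilon\big)\le2g\,9^{2N}e^{-Nt^2/2}\le2g\,e^{-3N}.$$

*Proof.* For a unit vector $u\in\mathbb C^N$, we have $u^*(LG)_au=N^{-1}\langle(LG)_a,uu^*\rangle$ and $|uu^*|^2=N$. This variable is thus centred Gaussian, of variance at most $\varepsilon^2/N$. The unit sphere has a $\frac14$-net of cardinality at most $9^{2N}$. The norm of a Hermitian matrix is at most twice the largest modulus of its quadratic form on this net. A union bound concludes. ∎

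We apply the lemma conditionally on $M$, or on $(M,G)$. In particular, almost surely $\|X_a\|\le8$ for large $N$. Also, all moments of $\|X_a\|$ and $\|Y_a\|$ are bounded uniformly in $N$ and $\beta$.

### 6.2. Spectral gap

The function $\Phi_\infty$ is discontinuous. To approximate it by polynomials, we need $0$ to be uniformly isolated in the spectrum of $D_X$.

**Proposition 6.2.** *There is $c>0$ such that almost surely, for large $N$ and all $H\in\mathcal H_N^0$,*
$$\big\langle H,(\mathrm{ad}_{X_1}^2+\mathrm{ad}_{X_2}^2)H\big\rangle\ge c\,|H|^2 .$$

*Proof.* We first consider projections, using nets of the Grassmannian as in [Sza]. For an orthogonal projection $P$ of rank $1\le r\le N/2$, set
$$e(P)=\Big(\sum_{a=1,2}\|(1-P)X_aP\|_{HS}^2\Big)^{1/2},$$
with the unnormalised Hilbert–Schmidt norm.

Condition on $M$, with spectral diameter at most $2R+1$. The covariance of each $X_a$ is then at least $\sigma^2\,\mathrm{Id}$, where $\sigma^{-2}=1+(2R+1)^2$. The two blocks $(1-P)X_aP$ form a Gaussian vector of real dimension $n=4r(N-r)$, with density at most $(N/(\pi\sigma^2))^{n/2}$. A ball of radius $s$ in $\mathbb R^n$ has volume at most $(2\pi es^2/n)^{n/2}$. Hence, for $u>0$,
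$$\mathbb P\big(e(P)\le u\sqrt r\ \big|\ M\big)\le(2u/\sigma)^{n}.$$

Fix a projection $P_0$ of rank $r$. Every projection of rank $r$ has the form $e^{Q}P_0e^{-Q}$, where $Q$ is skew-Hermitian, block off-diagonal with respect to $P_0$, and of norm at most $\pi/2$. These $Q$ lie in a space of real dimension $n/2$, and the parametrisation is $2$-Lipschitz in operator norm. So for $0<\zeta<1$, the projections of rank $r$ have a $\zeta$-net of cardinality at most $(8/\zeta)^{n/2}$.

Suppose that $\|X_a\|\le8$. If $P,P'$ have rank $r$ and $\|P-P'\|\le\zeta$, then $\|P-P'\|_{HS}\le\zeta\sqrt{2r}$, and so $|e(P)-e(P')|\le32\zeta\sqrt r$. The conditional probability that the norm bounds hold and that some $P$ of rank $r$ has $e(P)\le\zeta\sqrt r$ is thus at most
$$(8/\zeta)^{n/2}(66\zeta/\sigma)^n .$$
For a small fixed $\zeta$, this is at most $e^{-n/2}\le e^{-N}$. Summing over $r$ and $N$, we find that almost surely, for large $N$,
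$$e(P)^2\ge\zeta^2\,\mathrm{rank}\,P\qquad\text{whenever }\mathrm{rank}\,P\le N/2.\tag{12}$$

We conclude by the discrete Cheeger argument [Dod], used in a similar way in [Has]. Diagonalise $H$, with eigenvalues $b_p$. In this basis, set $w_{pq}=\sum_{a=1,2}|(X_a)_{pq}|^2$, so that $\sum_qw_{pq}\le128$. Let $\bar b$ be the median of the $b_p$, and let $u$ be the positive or the negative part of $b-\bar b$. Apply (12) to the superlevel sets of $u^2$, and then the Cauchy–Schwarz inequality:
$$\zeta^2\sum_pu_p^2\le\sum_{p<q}w_{pq}|u_p^2-u_q^2|\le\Big(\sum_{p<q}w_{pq}(u_p-u_q)^2\Big)^{1/2}\Big(256\sum_pu_p^2\Big)^{1/2}.$$
We add the resulting bounds for the two parts. Since $\sum_pb_p=0$,
$$\sum_{p<q}w_{pq}(b_p-b_q)^2\ge\frac{\zeta^4}{256}\sum_p(b_p-\bar b)^2\ge\frac{\zeta^4}{256}\sum_pb_p^2 .$$
This is the claim, with $c=\zeta^4/128$. ∎

### 6.3. Polynomial approximation of the two layers

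We use the following elementary fact. Suppose that tuples $W_N^{(n)}$, $n\ge1$, jointly converge strongly to $w^{(n)}$, and that $\limsup_N\|W_N-W_N^{(n)}\|\le\varepsilon_n$ with $\varepsilon_n\to0$. Then $\|w^{(n)}-w^{(n')}\|\le\varepsilon_n+\varepsilon_{n'}$, so $w^{(n)}$ has a norm limit $w$. Since polynomials are Lipschitz on bounded sets, $W_N$ converges strongly to $w$.

*Proof of Theorem 2.3.* By Proposition 5.1 and Theorem 2.1, the tuple $(M,G,G')$ almost surely converges strongly to $(\mathsf m,s,s')$. Here $(s,s')$ is a free semicircular system of $2g$ elements, free from $\mathsf m$.

Choose real polynomials $p_n$ within $1/n$ of $(1+t)^{-1/2}$ on $[0,(2R+1)^2]$. By (3), Lemma 6.1 and the Borel–Cantelli lemma, almost surely
$$\limsup_N\big\|X_a-p_n(\theta_a^2\mathrm{ad}_M^2)G_a\big\|\le8/n .$$
The approximants are fixed polynomials in $(M,G)$. Hence $(X,G')$ converges strongly to $(x,s')$, where
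$$x_a=\lim_np_n(\theta_a^2\,\mathrm{ad}_{\mathsf m}^2)\,s_a.\tag{13}$$

By Proposition 6.2 and the bound $\|X_a\|\le8$, the spectrum of $D_X$ eventually lies in
$$\Sigma=\{0\}\cup[\theta_2^2c,\ 256g].$$
On $\Sigma$, the function $\Phi_\beta$ is continuous and $\Phi_{\beta_N}\to\Phi_\beta$ uniformly. This includes the case $\beta=\infty$. Choose real polynomials $q_n$ within $1/n$ of $\Phi_\beta$ on $\Sigma$. As $G'$ is independent of $X$, Lemma 6.1 gives almost surely
$$\limsup_N\big\|Y_a-(q_n(D_X)G')_a\big\|\le16/n .$$
The approximants are fixed polynomials in $(X,G')$. Hence $(X,Y)$ converges strongly to $(x,y)$, where
$$y=\lim_nq_n(D_x)\,s',\qquad D_x=\big(\theta_a\theta_b\,\mathrm{ad}_{x_a}\mathrm{ad}_{x_b}\big)_{a,b}.\tag{14}$$
The limits (13) and (14) depend on the sequence $(\beta_N)$ only through $\beta$. ∎

### 6.4. Properties of the limit

*Proof of Theorem 2.4.* **Point 1.** Put $Z_a=(X_a+iY_a)/\sqrt2$, so that $\mu=-\sum_a\theta_a[Z_a,Z_a^*]$. For $\beta<\infty$, the function $e^{-\beta|\mu|^2/2}$ is proportional to
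$$\int_{\mathcal H_N^0}e^{i\langle M,\mu\rangle-|M|^2/(2\beta)}\,dM .$$
In an eigenbasis of $M$, the entry $(Z_a)_{pq}$ then has the complex Gaussian weight
$$\exp\big(-N(1+i\theta_a(m_p-m_q))\,|(Z_a)_{pq}|^2\big).$$
The total mass of these weights is proportional to $\prod_a\prod_{p<q}(1+\theta_a^2(m_p-m_q)^2)^{-1}$. So $M$ receives the law of Proposition 3.1.

It follows that $\mathbb E\,\mathrm{tr}\,w(Z)$ is the average over $M$ of the Wick sum in which $(Z_a)_{pq}$ is paired with $(Z_a^*)_{qp}$, with weight $N^{-1}(1+i\theta_a(m_p-m_q))^{-1}$. This identity extends to $\beta=\infty$, by Proposition 3.1 and the moment bounds following Lemma 6.1.

Each weight has modulus at most $1/N$. So, as for the GUE, the crossing pairings contribute $O(N^{-2})$. A non-crossing pairing has one free index per face. It contributes the integral in the statement, with $\rho$ replaced by the empirical measure of $M$. We conclude by Proposition 5.1, Theorem 2.3 and the same moment bounds.

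**Point 2.** Let $\beta^{(j)}\to\beta$, and fix a polynomial. By Theorem 2.3, we can choose $N_1<N_2<\dots$ as follows. Under $\mathbb P_{N_j,\beta^{(j)}}$, with probability at least $1-1/j$, the trace and norm of the polynomial are within $1/j$ of their master field values at $\beta^{(j)}$. Now apply Theorem 2.3 to the sequence equal to $\beta^{(j)}$ for $N_j\le N<N_{j+1}$. This proves continuity. The relation holds at $\beta=\infty$ because it holds for every $N$.

**Point 3.** For a self-adjoint polynomial $b$ in $(x,y)$, apply Proposition 6.2 to the traceless part of $b(X,Y)$, and let $N\to\infty$. Both sides of the inequality are additive over real and imaginary parts, and continuous for $\|\cdot\|_2$. So it holds for all $b$, and the centre is trivial. By point 1, $\tau(x_1)=0$ and $\tau(x_1^2)>0$. The choice $b=x_1$ then gives $[x_1,x_2]\ne0$.

**Point 4.** The computation in point 1 shows that $Z_{N,\beta}=\mathcal Z_N/\mathcal Z_N^0$. Here $\mathcal Z_N^0$ is defined like $\mathcal Z_N$, with the kernel $-\log|x|+\kappa x^2$. Up to a factor $e^{o(N^2)}$, it equals Mehta's integral
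$$\int_{\mathbb R^N}\prod_{p<q}(m_p-m_q)^2\,e^{-\frac N{2\beta}\sum_pm_p^2}\,dm=(2\pi)^{N/2}(\beta/N)^{N^2/2}\prod_{j=1}^Nj!\,.$$
Hence $N^{-2}\log\mathcal Z_N^0\to\frac12\log\beta-\frac34$. Proposition 5.1 concludes the proof. ∎

## Appendix A. An explicit Fourier multiplier

**Lemma A.1.** *The kernels $B$ and $J$ of Section 4.3 are positive and strictly decreasing on $(0,\infty)$. Convolution by $B$ is the multiplier $|\xi|/(e^{|\xi|}-1)$. For bounded $u\in L^2(\mathbb R)$, the multiplier $|\xi|/(1-e^{-|\xi|})$ applied to $u$ is given by (7) on every open set where $u$ is smooth.*

*Proof.* Positivity is clear, as is the monotonicity of $J$. The inequality $B'<0$ amounts to $\sinh^3t>t^3\cosh t$ for $t>0$. Since $4\sinh^3t=\sinh3t-3\sinh t$, comparing Taylor coefficients reduces it to
$$3^{2n+3}-3\ge4(2n+1)(2n+2)(2n+3).$$
This holds for all $n\ge0$, strictly for $n\ge2$.

We have $|\xi|/(e^{|\xi|}-1)=\sum_{n\ge1}|\xi|e^{-n|\xi|}$ in $L^1$. The $n$-th term has inverse Fourier transform $\pi^{-1}\mathrm{Re}\,(n+ir)^{-2}$. These functions sum to $B(r)$, because
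$$\sum_{n\in\mathbb Z}(n+ir)^{-2}=-\frac{\pi^2}{\sinh^2\pi r}.$$
In particular $\int B=1$.

Finally, $|\xi|/(1-e^{-|\xi|})=|\xi|+|\xi|/(e^{|\xi|}-1)$. Write $d(r)=2u(x)-u(x+r)-u(x-r)$. The two multipliers on the right give, at the point $x$,
$$\int_0^\infty\frac{d(r)}{\pi r^2}\,dr\qquad\text{and}\qquad u(x)-\int_0^\infty d(r)B(r)\,dr .$$
Since $J(r)=1/(\pi r^2)-B(r)$, their sum is (7). ∎
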